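\documentclass[11pt]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\renewcommand{\H}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Orbits of Zariski dense subgroups in strata]{Orbits of Zariski dense subgroups of $\SL(2,\R)$ in strata of translation surfaces}
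\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lanneau and Nguyen proved that a $\GL^+(2,\R)$-orbit in a three-dimensional Prym eigenform locus is closed, or dense in a component. We show that much smaller groups have the same orbit closures as $\SL(2,\R)$, in every stratum and in every rank. If a Zariski dense subsemigroup $\Gamma$ of $\SL(2,\R)$ has a trace which is not an algebraic integer, then $\ol{\Gamma x}=\ol{\SL(2,\R)x}$ for every translation surface $x$. The same holds for every lattice $\Gamma$ if the orbit closure has rank at least two.

The main step applies to all finitely supported Zariski dense random walks: an ergodic stationary measure is either $\SL(2,\R)$-invariant, or carried by finitely many isotropic affine leaves defined over $\ol\Q$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\H$ be the set of area one surfaces in a stratum of Abelian differentials of genus $\mathsf g$. The group $G=\SL(2,\R)$ acts on $\H$, and much of the geometry of a surface $x$ is governed by the closure of $Gx$. McMullen classified these closures in genus two~\cite{Mc07}, and constructed the Prym eigenform loci $\Omega E_D(\kappa)$ in genus up to five~\cite{Mc06}. For the loci of complex dimension three, Lanneau and Nguyen~\cite[Theorem 1.1]{LN} proved that a non-closed $\GL^+(2,\R)$-orbit is dense in a connected component. By Eskin, Mirzakhani and Mohammadi~\cite{EM,EMM}, in any stratum $\ol{Gx}$ is an affine invariant submanifold $\M$, and it carries a natural probability measure $m_\M$.

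One may ask how much of $G$ is needed for such statements. The upper triangular group has the same orbit closures as $G$~\cite{EMM}. The horocycle flow is rigid on three-dimensional eigenform loci~\cite{BSW,CWY}, but it has fractal orbit closures in strata~\cite{CSW}. On tori and homogeneous spaces, Bourgain--Furman--Lindenstrauss--Mozes~\cite{BFLM} and Benoist--Quint~\cite{BQ} showed that Zariski density is enough for rigidity, even for discrete groups of infinite covolume.

For strata, the random walks of~\cite{EM,EMM} are driven by absolutely continuous measures on $G$. Brown, Eskin, Filip and Rodriguez Hertz~\cite{BEFR} treat finitely supported measures on general manifolds. Their classification assumes that no invariant subbundle has a negative sum of Lyapunov exponents, and this is not known in our situation. Our first result is the following.

\begin{Theorem}\label{thm:main}
Let $\Gamma$ be a Zariski dense subsemigroup of $G$. Assume that
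\begin{itemize}
\item[$(*)$] there is $\gamma\in\Gamma$ such that no $\operatorname{tr}(\gamma^n)$, $n\geq1$, is an algebraic integer of degree at most $\mathsf g$.
\end{itemize}
Then $\ol{\Gamma x}=\ol{Gx}$ for every $x\in\H$. If $\Gamma$ is generated by the support of a finitely supported probability measure $\mu$, then for every $x\in\H$,
\[
\frac1n\sum_{k=0}^{n-1}\mu^{*k}*\delta_x\longrightarrow m_{\ol{Gx}}.
\]
\end{Theorem}

In particular the dichotomy of~\cite{LN} takes the following form.

\begin{Corollary}
Let $x$ be an area one surface in a Prym eigenform locus of complex dimension three, and let $\Gamma$ be as in Theorem~\ref{thm:main}. Then $\ol{\Gamma x}$ is either a closed $G$-orbit, or the area one part of a component of the locus.
\end{Corollary}

\begin{Remark}\hfill
\begin{itemize}
\item Condition $(*)$ holds as soon as one trace is not an algebraic integer. It therefore excludes only countably many conjugacy classes of finitely generated Zariski dense groups. It holds for the group generated by $\left(\begin{smallmatrix}1&9/2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, which is discrete of infinite covolume.
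\item Some condition is necessary. There are eigenforms in genus two, with non-closed orbit, whose stabilizer is Zariski dense~\cite{Mc03}.
\end{itemize}
\end{Remark}

Theorem~\ref{thm:main} comes from a result on stationary measures that needs no hypothesis on traces. Let $x=(X,\omega)$ have zero set $\Sigma$. Let $T\subset H^1(X,\Sigma;\R)$ be a subspace which, for the intersection form, is orthogonal to
\[
W=T\oplus\R\operatorname{Re}\omega\oplus\R\operatorname{Im}\omega .
\]
The surfaces near $x$ with periods in $[\omega]+T\otimes\mathbb C$ have area one, and they define the same space $W$. These germs foliate the space of pairs $(x,T)$. We call a leaf of this foliation, or its image in $\H$, an {\em isotropic leaf}. It is {\em algebraic} if $T$ and $W$ are defined over $\ol\Q$. Points and leaves of the kernel foliation are examples of isotropic leaves. The group $G$ permutes the algebraic isotropic leaves.

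\begin{Theorem}\label{thm:stat}
Let $\mu$ be a finitely supported probability measure on $G$ whose support generates a Zariski dense subgroup $\Gamma$. Let $\nu$ be an ergodic $\mu$-stationary probability measure on $\H$. Then
\begin{enumerate}
\item either $\nu=m_\M$ for an affine invariant submanifold $\M$, or
\item $\nu$ is carried by finitely many algebraic isotropic leaves, which are permuted by $\Gamma$. In this case $\Gamma$ has a subgroup of finite index all of whose traces are algebraic integers of degree at most $\mathsf g$.
\end{enumerate}
\end{Theorem}

Lattices such as $\SL(2,\Z)$ may fail $(*)$. We treat them by a separate argument.

\begin{Theorem}\label{thm:lattice}
Let $\Gamma$ be a lattice in $G$. If $\ol{Gx}$ has rank at least two, then $\ol{\Gamma x}=\ol{Gx}$.
\end{Theorem}

\begin{Remark}\hfill
\begin{itemize}
\item If $\Gamma$ is the Veech group of a Veech surface, the results of~\cite{BEFR} on products of strata already describe $\ol{\Gamma x}$ in terms of linear equations. Theorem~\ref{thm:lattice} applies to all lattices and does not use~\cite{BEFR}.
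\item We do not reach the full analogue of the Benoist--Quint theorem. One expects that the leaves in Theorem~\ref{thm:stat}(2) are always closed and tangent to the kernel foliation, and that they account for all exceptional orbit closures. We prove neither statement. When $(*)$ fails, orbit closures are determined here only in the situation of Theorem~\ref{thm:lattice}.
\end{itemize}
\end{Remark}

\subsection*{Outline of the paper}
Section~\ref{sec:back} fixes the notation, and Section~\ref{sec:rec} shows that the walk does not escape to infinity. We then code a trajectory by its steps in $G$ together with the integer matrices of the Kontsevich--Zorich cocycle. If $\nu$ is not $G$-invariant, the proof of Theorem~\ref{thm:stat} has three steps.
\begin{enumerate}
\item The symbols with index $O(n)$ determine the surface up to $e^{-n}$ (Section~\ref{sec:drift}). The only difficulty lies in the direction of the geodesic flow. It is resolved by the exponential drift of Benoist and Quint~\cite{BQ}, which we need only along $G$-orbits.
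\item Past and future are therefore almost independent. It follows that the linear span $V$ of the conditional measure given the past ranges over a set of dimension zero (Section~\ref{sec:span}). The almost independence is in the spirit of Barreira, Pesin and Schmeling~\cite{BPS}.
\item By the pigeonhole principle, many integer matrices almost preserve $V$. Their eigenvectors give algebraic approximations at all scales, and these must stabilize (Section~\ref{sec:dioph}). A similar stabilization is used by Breuillard and Varj\'u~\cite{BV}.
\end{enumerate}
Theorem~\ref{thm:main} is deduced in Section~\ref{sec:main}. Theorem~\ref{thm:lattice} is proved in Section~\ref{sec:lattice}, starting from Ratner's analysis of joinings~\cite{Ra}.

\section{Background}\label{sec:back}

We write $a_t=\operatorname{diag}(e^t,e^{-t})$, $u_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$, $U=\{u_s\}$ and $P=\{a_tu_s\}$. The letters $c,C$ denote positive constants which may change from line to line.

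\subsection{Period coordinates}
As in~\cite{EM} we replace $\H$ by a component of a finite cover which is a manifold. Our statements descend from this cover. For $x=(X,\omega)$ put $H_x=H^1(X,\Sigma;\R)$ and $d=\dim H_x$. The intersection form $\langle\,,\rangle$ on $H_x$ is pulled back from absolute cohomology. We record the periods of $x$ by the map
\[
\Theta_x:\R^2\to H_x,\qquad (\Theta_xv)(\gamma)=\det\Big(v,\int_\gamma\omega\Big).
\]
It satisfies $\langle\Theta_xv,\Theta_xv'\rangle=\det(v,v')$. Its image is the {\em tautological plane}, and we denote the orthogonal of this plane by $H^0_x$.

The length of a shortest saddle connection is $\sys(x)$. The norm $\|w\|_x=\sup_\gamma|w(\gamma)|/|\gamma|$, where $\gamma$ runs over saddle connections, is continuous and defines a Finsler distance $\dist$ on $\H$~\cite{AGY}. Each $g\in G$ is $\|g\|^2$-Lipschitz.

Choose measurably a Delaunay triangulation of each surface, and identify it with one of finitely many combinatorial models. The model, together with the level structure, is the {\em type} of $x$. A fixed integral basis for each model identifies $H_x$ with $\R^d$. A surface is determined by its type and by $\Theta_x$. Delaunay edges have length at most $C/\sys(x)$, and so do the radii of the circumscribed discs~\cite{MS}. Hence the triangles have area at least $c\sys(x)^4$, and $\|\cdot\|_x$ agrees with the Euclidean norm up to a factor $C\sys(x)^{-C}$.

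The affine map $x\to gx$ identifies $H_x$ with $H_{gx}$. Its matrix $A(g,x)\in\GL(d,\Z)$ satisfies
\begin{equation}\label{eq:cocycle}
\Theta_{gx}\,g=A(g,x)\,\Theta_x,\qquad \log\|A(g,x)^{\pm1}\|\le C\big(1+\log\|g\|+|\log\sys(x)|\big).
\end{equation}

\subsection{Invariant submanifolds}\label{sec:EM}
We use the following results.
\begin{itemize}
\item[(a)] Each $G$-orbit closure $\M$ is a properly immersed submanifold, locally the area one part of $H_\M\otimes\R^2$ for a subspace $H_\M\subset H_x$. There are countably many of them. The affine measure $m_\M$ is $G$-ergodic, has support $\M$, and gives no mass to self-intersections. Every $P$-invariant probability measure is a convex combination of the $m_\M$~\cite{EM,EMM}.
\item[(b)] For every $x$, the measures $\frac1S\int_0^S\int_0^1\delta_{a_tu_sx}\,ds\,dt$ converge to $m_{\ol{Gx}}$ as $S\to\infty$~\cite{EMM}.
\item[(c)] For every ergodic $a_t$-invariant probability measure, the Lyapunov exponents of the cocycle on $H^0$ lie in $(-1,1)$. This is Forni's theorem~\cite{Fo}; the relative part of $H^0$ only contributes zeros.
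\end{itemize}
By the Mautner phenomenon $m_\M$ is ergodic under $U$ and under $a_t$. The {\em rank} of $\M$ is half the rank of the intersection form on $H_\M$ (see~\cite{AEM}).

\subsection{Products of random matrices}
Up to Section~\ref{sec:main}, $\mu$ is as in Theorem~\ref{thm:stat}. We use classical results of Furstenberg, Le Page and Guivarc'h (see~\cite{BQbook}). The Lyapunov exponent $\lambda$ of $\mu$ is positive, and $\frac1n\int\log|gv|\,d\mu^{*n}(g)\to\lambda$ uniformly over unit vectors $v$. There are $\delta,\theta\in(0,1)$ such that for all unit vectors $v$, all lines $\xi,\xi'$ and all $r>0$,
\begin{gather}
\int|gv|^{-\delta}\,d\mu^{*n}(g)\le C\theta^n,\label{eq:contract}\\
\mu^{*n}\{g:\angle(g\xi,\xi')\le r\}\le C(r^\delta+\theta^n).\label{eq:holder}
\end{gather}
In particular the stationary measure on $\R\PP^1$ vanishes on sets of Hausdorff dimension zero. The same holds for the inverse walk.

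\subsection{Leafwise measures}
Let $(Z,\mathbf P)$ be a standard probability space with a Borel action $(u_s)$ of $\R$ with discrete stabilizers. The {\em leafwise measure} $\sigma(z)$ is a Radon measure on $\R$, defined up to a scalar, which describes $\mathbf P$ along the orbit of $z$ (see~\cite[\S4]{BQ}). It is essentially unique. If $z$ and $u_sz$ both lie in a suitable conull set, then $\sigma(u_sz)$ is proportional to the translate of $\sigma(z)$ by $-s$. The action preserves $\mathbf P$ if and only if $\sigma$ is almost everywhere Lebesgue measure. We normalize by $\int\max(0,1-|s|)\,d\sigma=1$ and use the vague topology. We call $\sigma(z)$ {\em aperiodic} if it is not proportional to any of its nontrivial translates.

\begin{Lemma}\label{lm:leafwise}
Suppose that a flow $\phi_t$ preserves $\mathbf P$ and satisfies $\phi_tu_s=u_{e^{2t}s}\phi_t$. Then almost every $\sigma(z)$ is either aperiodic or Lebesgue measure.
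\end{Lemma}

\begin{proof}
The translations which preserve $\sigma(z)$ up to a scalar form a closed subgroup of $\R$, and $\phi_t$ dilates this subgroup by $e^{2t}$. By Poincar\'e recurrence it is $0$ or $\R$. In the second case $\sigma(z)$ has a density proportional to $e^{\kappa s}$. The flow also rescales $\kappa$, so $\kappa=0$.
\end{proof}

\section{Recurrence of the random walk}\label{sec:rec}

We prove an analogue for $\mu$ of the estimate of Eskin and Masur~\cite{EMa} for circle averages. The first lemma goes back to~\cite{KMS}; see also~\cite{MW}.

\begin{Lemma}\label{lm:isolated}
There are $\eta,\eps_0\in(0,1)$ with the following property. If $\sys(x)<\eps\le\eps_0$, then $x$ has a saddle connection $\gamma$ with $|\gamma|\le\eps^{1/2}$ such that every saddle connection crossing $\gamma$ has length at least $\eps^{-\eta}|\gamma|$.
\end{Lemma}

\begin{proof}
Build a triangulation $e_1,\dots,e_E$ by choosing at each step a shortest new saddle connection that crosses none of the previous ones. Since the area is one, $|e_E|\ge c$. So for small $\eps$ there is $i$ with $|e_i|\le\eps^{1/2}$ and $|e_{i+1}|\ge\eps^{-1/2E}|e_i|>2|e_i|$. Cut along $e_1,\dots,e_i$. Let $Y$ be the completion of the piece containing $e_{i+1}$, and let $\gamma$ be a boundary edge of $Y$.

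Every corner of $Y$ has angle at least $\pi$. Otherwise, sweep out the triangle spanned by the two edges at that corner. If we meet a zero, we get a new saddle connection of length at most $|e_i|$. If not, the third side has length at most $2|e_i|$, and it is new because $Y$ is not a triangle. Both contradict the choice of $i$. Thus the boundary lines of the $\mathrm{CAT}(0)$ universal cover of $Y$ are geodesics.

Let $\gamma'$ cross $\gamma$, and follow it into $Y$ until it meets a zero or the boundary. In the universal cover, this arc ends at an interior zero or on another boundary line. Slide its ends along boundary edges to zeros, and tighten. The resulting geodesic has length at most $|\gamma'|+2|e_i|$, and it contains a saddle connection not lying in the boundary. Hence $|\gamma'|\ge|e_{i+1}|-2|e_i|$, and we may take $\eta=1/4E$.
\end{proof}

\begin{Lemma}\label{lm:norm}
Let $h_n=g_n\cdots g_1$, where the $g_i$ are independent of law $\mu$. For every unit vector $v$,
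\[
\EE\sup_n\big(\|h_n\|/|h_nv|\big)^{\delta/2}\le C .
\]
\end{Lemma}

\begin{proof}
Put $v_j=h_jv$ and write $h_jv^\perp=s_jv_j+v_j^\perp/|v_j|^2$. Then $|s_{j+1}-s_j|\le C|v_j|^{-2}$. Hence $\|h_n\|/|v_n|\le C\sum_{j\ge0}|v_j|^{-2}$, and \eqref{eq:contract} applies.
\end{proof}

\begin{Proposition}\label{prop:rec}
There are $\alpha,C>0$ such that $\limsup_n\int\sys(gx)^{-\alpha}d\mu^{*n}(g)\le C$ for every $x\in\H$. Consequently $\int\sys^{-\alpha}d\nu\le C$ for every stationary probability measure $\nu$.
\end{Proposition}

\begin{proof}
Put $x_n=h_nx$, $\alpha=\eta\delta/8$ and $I_n=\EE\sys(x_n)^{-\alpha}$. Call a saddle connection {\em isolated} if all those which cross it are strictly longer. Isolated saddle connections do not cross each other, so their number is bounded.

Suppose $\sys(x_n)<\eps\le\eps_0$, and take $\gamma$ from Lemma~\ref{lm:isolated}. Let $m$ be minimal such that $\gamma$ is isolated on $x_m,\dots,x_n$. By \eqref{eq:contract}, the case $m=0$ has probability at most $C\theta^n\eps^{\delta/2}\sys(x)^{-\delta}$.

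If $m\ge1$, then on $x_m$ some saddle connection of length at most $C|\gamma|$ crosses $\gamma$. Let $v$ be the unit direction of $\gamma$ on $x_m$, and let $h=g_n\cdots g_{m+1}$. Then
\[
\|h\|/|hv|\ge c\,\eps^{-\eta}\qquad\text{and}\qquad|hv|\le\sys(x_m)^{-1}.
\]
Given $x_m$ there are boundedly many choices for $v$. By Lemma~\ref{lm:norm} and \eqref{eq:contract}, the conditional probability of this event is at most
\[
C\min\big(\eps^{\eta\delta/2},\ \theta^{n-m}\sys(x_m)^{-\delta}\big)\le C\eps^{2\alpha}\theta_1^{n-m}\sys(x_m)^{-\alpha},\qquad\theta_1=\theta^{\alpha/\delta}.
\]
Thus for all $\eps>0$ the event $\sys(x_n)<\eps$ has probability at most $C\eps^{2\alpha}J_n$, where
\[
J_n=1+\theta^n\sys(x)^{-\delta}+\sum_{m=1}^n\theta_1^{n-m}I_m .
\]
It follows that $I_n\le\int_0^\infty\min(1,CJ_nt^{-2})\,dt\le CJ_n^{1/2}$. This shows first that $(I_n)$ is bounded, and then that $I=\limsup I_n$ satisfies $I\le C(1+I)^{1/2}$. For the last assertion, apply stationarity and Fatou's lemma to truncations of $\sys^{-\alpha}$.
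\end{proof}

\section{Coding and exponential drift}\label{sec:drift}

In Sections~\ref{sec:drift}--\ref{sec:dioph}, $\nu$ is an ergodic stationary probability measure.

\subsection{The skew product and its suspension}
Let $b=(b_j)_{j\in\Z}$ have law $\mu^{\otimes\Z}$, and let $\nu_b=\lim b_{-1}\cdots b_{-n}\nu$. Let $\Omega$ be the space of pairs $z=(b,x)$, with the measure $d\PP=d\nu_b(x)\,d\mu^{\otimes\Z}(b)$. The map $F(b,x)=(\text{shift of }b,\,b_0x)$ is invertible, measure preserving and ergodic. The {\em future} $(b_j)_{j\ge0}$ is independent of $((b_j)_{j<0},x)$. For a function $f$ we write $f_j=f\circ F^j$.

Let $\xi^+$ and $\xi^-$ be the Oseledets lines in $\R^2$, with exponents $\lambda$ and $-\lambda$. The first depends only on $(b_j)_{j<0}$, and the second only on the future.

Let $\widehat\Omega$ be the space of triples $\hat z=(b,x,v)$ with $v\in\xi^+\setminus0$, with the measure $d\PP\,dv/|v|$. We extend $F$ by $v\mapsto b_0v$. The function $\tau=\log\sum_{j\le0}|v_j|$ does not depend on the future. Along an orbit it increases strictly from $-\infty$ to $\infty$, with bounded steps. Hence each set
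\[
\widehat\Omega_r=\{\tau_{-1}<-r\le\tau_0\},\qquad r\ge0,
\]
is a fundamental domain for $F$ of finite measure. We identify $\widehat\Omega/F$ with $\widehat\Omega_0$, and let $\mathbf P$ be the normalized measure. It is preserved by the flow $\phi_t:v\mapsto e^{-t}v$.

Let $k\in G$ be the matrix with first column $v$ and second column in $\xi^-$. Then $k_1=b_0k$. So the surface $q=k^{-1}x$ is $F$-invariant, and $q\circ\phi_t=a_tq$. In particular $q_*\mathbf P$ is $a_t$-invariant.

By \eqref{eq:cocycle} and Proposition~\ref{prop:rec}, the cocycle $A=A(b_0,x)$ is log-integrable. The lines $\Theta\xi^\pm$ have exponents $\pm\lambda$. For infinitely many $n$, the surfaces $x_n$ and $a_{\log|v_n|}q$ lie in a compact set and differ by a bounded element of $G$. Since $\log|v_n|\sim\lambda n$, Forni's theorem gives:
\begin{equation}\label{eq:gap}
\text{the exponents of $A$ on $H^0$ lie in $[-\chi,\chi]$, for some }\ 0\le\chi<\lambda .
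\end{equation}

The {\em symbol} of $z$ is $Q=(b_0,A,\text{type of }x_0,\text{type of }x_1)$. It has finite entropy, since $A$ is an integer matrix with a finite logarithmic moment. By \eqref{eq:gap}, the four lines $\xi^\pm$ and $\Theta\xi^\pm$ are simple extreme Oseledets spaces. They are therefore exponentially well approximated by singular directions of finite products. So there is $c_0>0$ such that, almost surely for large $N$,
\begin{equation}\label{eq:lines}
\begin{aligned}
&Q_{-N},\dots,Q_{-1}\ \text{ determine $\xi^+$ and $\Theta\xi^+$ up to }e^{-c_0N},\\
&Q_0,\dots,Q_{N-1}\ \text{ determine $\xi^-$ and $\Theta\xi^-$ up to }e^{-c_0N}.
\end{aligned}
\end{equation}

\subsection{Changing the future}
The matrix $ku_sk^{-1}$ depends only on $v$. The formula $u_s(b,x,v)=(b,ku_sk^{-1}x,v)$ defines an action which commutes with $F$, and which acts on $q$ as the horocycle flow. Let $\sigma$ denote its leafwise measures on $\widehat\Omega_0$.

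\begin{Lemma}\label{lm:aperiodic}
If $\nu$ is not $G$-invariant, then $\sigma$ is almost everywhere aperiodic.
\end{Lemma}

\begin{proof}
The set where $\sigma$ is Lebesgue measure is invariant under $F$ and under rescaling of $v$, so it is null or conull. By Lemma~\ref{lm:leafwise} it suffices to exclude the second case.

In that case almost every measure $k^{-1}\nu_b$ is $U$-invariant. Their average $q_*\mathbf P$ is $P$-invariant, so it is a countable combination of the $U$-ergodic measures $m_\M$. By uniqueness of the ergodic decomposition, almost every $k^{-1}\nu_b$ is such a combination. Then $\nu_b$ is $G$-invariant, and so is $\nu$.
\end{proof}

Let $\hat z\in\widehat\Omega_0$ and $r\ge0$, and let $m\ge0$ be the integer with $F^{-m}\hat z\in\widehat\Omega_r$. Every $m\geq0$ occurs for some rational $r$. Given a sequence $\beta=(\beta_j)_{j\ge0}$ of law $\mu^{\otimes\mathbb N}$, replace the future of $F^{-m}\hat z$ by $\beta$, and then iterate $F$ until $\widehat\Omega_0$ is reached. Call the result $\hat z^{r,\beta}$.

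Let $\cB_r$ be the $\sigma$-algebra generated by all the coordinates of $F^{-m}\hat z$ except its future. These $\sigma$-algebras decrease with $r$. On $\widehat\Omega_r$ the future is independent of the other coordinates, and the action of $u_s$ does not involve it. Hence, almost surely,
\begin{equation}\label{eq:resample}
\mathbf P(K\mid\cB_r)(\hat z)=\mu^{\otimes\mathbb N}\{\beta:\hat z^{r,\beta}\in K\},\qquad\sigma(\hat z^{r,\beta})=\sigma(\hat z).
\end{equation}
If $v_{-m},v^*_{-m}$ are the columns of $k_{-m}$, the change of future replaces $k_{-m}$ by $k_{-m}u_{-s}$, where
\begin{equation}\label{eq:s}
v^*_{-m}-s\,v_{-m}\in\xi^-(\beta).
\end{equation}

\subsection{The symbols determine the surface}

\begin{Proposition}\label{prop:coding}
Suppose that $\nu$ is not $G$-invariant. There are an integer $C_0$ and countably many sets covering almost all of $\Omega$ such that the following holds on each of them, for all large $n$. If $N=C_0n$ and $Q_j(z)=Q_j(z')$ for $-N\le j<N$, then
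\[
\|\Theta(z)-\Theta(z')\|\le e^{-n}\qquad\text{and}\qquad\angle(\xi^-(z),\xi^-(z'))\le e^{-n}.
\]
\end{Proposition}

\begin{proof}
We take $C_0$ large, so that $\Lambda=c_0C_0$ is large in terms of $\mu$. The bound on $\xi^-$ follows from \eqref{eq:lines}.

By Lusin's theorem, choose a compact set $K\subset\widehat\Omega_0\cap\{\tau_0>0\}$, of measure close to one, on which $\sigma$, $k$, $\tau_{-1}$, $\tau_0$, $\Theta$ and the type are continuous. We take it inside the conull set where $\sigma$ is aperiodic and compatible with translations. By Doob's maximal inequality and Egorov's theorem, there is a compact set $K'\subset K$, still of measure close to one, on which:
\begin{itemize}
\item \eqref{eq:resample} holds and $\mathbf P(K\mid\cB_r)\ge0.9$, for all rational $r\ge0$;
\item \eqref{eq:lines} and the Oseledets limits hold uniformly.
\end{itemize}
It suffices to prove the bound on $\Theta$ for sufficiently close points of $K'$. We can then cut $K'$ into small pieces and project them to $\Omega$.

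Suppose that this fails. Then there is a sequence of pairs $\hat z,\hat z'\in K'$ with a common limit, with the same symbols between $-N$ and $N-1$, and with $\|\Theta-\Theta'\|>e^{-n}$, where $n\to\infty$. We omit the index of the sequence. By \eqref{eq:lines}, the columns of $\Theta'k$ are within $O(e^{-\Lambda n})$ of multiples of the columns of $\Theta k$. Both surfaces have area one, so the product of the two multipliers is $1+O(e^{-\Lambda n})$. Therefore
\begin{equation}\label{eq:displacement}
\dist(x',ka_tk^{-1}x)=O(e^{-\Lambda n}),\qquad\text{where } t\to0\text{ and }|t|\ge ce^{-n}.
\end{equation}

Put $R_m=|v^*_{-m}|/|v_{-m}|$. We have $R_0\le C$, $R_{m+1}\le CR_m$ and $R_m\ge ce^{\lambda m}$. Let $m$ be the first index with $R_m|t|\ge1$. Then $R_m|t|\le C$, $m\to\infty$ and $m\le n/\lambda+O(1)$. Change the futures of $F^{-m}\hat z$ and $F^{-m}\hat z'$ to the same $\beta$, and call the resulting points $\tilde z,\tilde z'\in\widehat\Omega_0$. The law of $\xi^-(\beta)$ has no atoms. Using Lemma~\ref{lm:norm}, we can therefore choose $\beta$ so that, for a fixed $\kappa>0$:
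\begin{enumerate}
\item[(i)] $\tilde z,\tilde z'\in K$, $\sigma(\tilde z)=\sigma(\hat z)$ and $\sigma(\tilde z')=\sigma(\hat z')$;
\item[(ii)] $\xi^-(\beta)$ makes an angle at least $\kappa$ with $v_{-m}$ and with $v^*_{-m}$;
\item[(iii)] $|\beta_j\cdots\beta_0v_{-m}|\ge\kappa\|\beta_j\cdots\beta_0\|\,|v_{-m}|$ for all $j$.
\end{enumerate}

We claim that the two new orbits reach $\widehat\Omega_0$ at the same time. We have $v'=(1+o(1))v+O(e^{-\Lambda n})$. Since $\Lambda$ is large, $|v'_{-m}-v_{-m}|=o(|v_{-m}|)$. By (iii), the relative difference of the two vectors stays $o(1)$ along the new orbits. The indices before $-m$ contribute $o(1)$ to both sums $e^{\tau}$. Finally $\tau_{-1}\le-c$ and $\tau_0\ge c$ on $K$. The claim follows.

So, along a subsequence, $\tilde z$ and $\tilde z'$ converge to points of $K$ with the same coordinates $b$ and $v$. Their surfaces are $\tilde x=hx$ and $\tilde x'=hx'$ for the same $h\in G$. By \eqref{eq:s} and (ii), $h=\tilde ku_sk^{-1}$ with $cR_m\le|s|\le CR_m$. In particular $\|h\|\le Ce^n$, and \eqref{eq:displacement} gives
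\[
\dist\big(\tilde x',\ \tilde k\,u_sa_tu_{-s}\,\tilde k^{-1}\tilde x\big)=O(e^{(2-\Lambda)n})\longrightarrow0 .
\]
Since $c\le|st|\le C$, we may assume that $u_sa_tu_{-s}=u_{s(1-e^{2t})}a_t$ converges to $u_p$ with $p\ne0$. The two limit points are then $z_\infty$ and $u_pz_\infty$. By (i) and continuity, $\sigma(z_\infty)=\sigma(u_pz_\infty)$. This contradicts aperiodicity.
\end{proof}

\section{The linear span of the conditional measures}\label{sec:span}

In this section and the next we assume that $\nu$ is not $G$-invariant.

We work in $\R^d\oplus\R^2$, with the cocycle $\hat A=A\oplus b_0$ and the alternating form $\langle\,,\rangle\oplus(-\det)$. This form depends only on the type, and the cocycle respects it. The graph $\{(\Theta v,v)\}$ is an equivariant isotropic plane. Let $\ell^\pm$ be the lines in this graph above $\xi^\pm$, and define the $\sigma$-algebras
\[
\cP=\sigma\big((Q_j)_{j<0},\ \ell^+\big),\qquad\cF=\sigma\big((Q_j)_{j\ge0},\ \ell^-\big).
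\]
The shifted $\sigma$-algebra $\cP_j=F^{-j}\cP$ is generated by $\cP$ and $Q_0,\dots,Q_{j-1}$.

Let $V$ be the smallest subspace which contains $\ell^-$ almost surely, conditionally on $\cP$. It is $\cP$-measurable. Since $\cP\subset\cP_1$ we have $V_1\subset\hat AV$. By ergodicity $\dim V$ is constant, and $V_1=\hat AV$. The line $\xi^-$ is independent of $(\cP,x)$ and has no atoms, so $V$ contains the graph of $\Theta$. Also $V$ is orthogonal to $\ell^+$, because $\ell^-$ is.

\subsection{Past and future are almost independent}
For a discrete random variable $Y$, let $i(Y\mid\cB)$ be minus the logarithm of the conditional probability of the observed value of $Y$. If $\cB\subset\cB'$, then $\EE\exp\big(i(Y\mid\cB')-i(Y\mid\cB)\big)\le1$. So along any sequence of such data, the Borel--Cantelli lemma gives
\begin{equation}\label{eq:info}
i(Y_n\mid\cB_n')\le i(Y_n\mid\cB_n)+o(n)\qquad\text{almost surely.}
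\end{equation}
Similarly, if $Y_n$ takes boundedly many values on the intersection of a set $K$ with each atom of $\cB_n$, then $i(Y_n\mid\cB_n)=o(n)$ almost surely on $K$.

Partition the projective space of $\R^d\oplus\R^2$ into cells of diameter at most $e^{-n}$, so that a ball of radius $e^{-n}$ meets boundedly many cells. Let $h$ be the entropy of the process $(Q_j)$.

\begin{Lemma}\label{lm:indep}
Put $N=C_0n$ and $w=(Q_0,\dots,Q_{N-1})$, and let $y$ be the cell of $\ell^-$. Almost surely,
\[
i(w\mid\cP)=Nh+o(n)\qquad\text{and}\qquad i(w,y)\le Nh+o(n).
\]
\end{Lemma}

\begin{proof}
We first show that $\ell^+$ is conditionally independent of $(Q_j)_{j\ge0}$ given $(Q_j)_{j<0}$. The past symbols determine unit vectors $e\in\xi^+$ and $f\in\Theta\xi^+$. The line $\ell^+$ is then given by the number $\rho\in\R^*$ with $\Theta e=\rho f$. The ratio $\rho_n/\rho_0$ is a function of $(Q_j)_{j<n}$. So for a unitary character $\psi$ of $\R^*$,
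\[
\big|\EE\big(\psi(\rho_0)\mid(Q_j)_{j<n}\big)\big|=\big|\EE\big(\psi(\rho_n)\mid(Q_j)_{j<n}\big)\big| .
\]
By stationarity the martingale on the left has constant $L^2$ norm, so it is constant in $n$. This is the desired independence. The same argument applies to $\ell^-$, with time reversed.

Put $u=(Q_{-N},\dots,Q_{-1})$. By the theorems of Birkhoff and Shannon--McMillan--Breiman, each of $i(w\mid\cP)$, $i(u\mid\cF)$, $i(w)$ and $i(u)$ equals $Nh+o(n)$. Proposition~\ref{prop:coding} gives $i(y\mid u,w)=o(n)$. The pair $(w,y)$ is $\cF$-measurable, so by \eqref{eq:info},
\begin{align*}
i(w,y)&=i(w)+i(u\mid w)+i(y\mid u,w)-i(u\mid w,y)\\
&\le i(w)+i(u)-i(u\mid\cF)+o(n)=Nh+o(n).\qedhere
\end{align*}
\end{proof}

\subsection{Non-concentration near hyperplanes}
For a linear form $f$ and a line $\ell$, let $|f(\ell)|$ be the modulus of $f$ on a unit vector of $\ell$.

\begin{Lemma}\label{lm:nonconc}
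There are sets $K\subset\Omega$ of measure arbitrarily close to one with the following property. For some $c,C>0$, almost surely, for all linear forms $f$ with $\|f|_V\|=1$ and all $r>0$,
\[
\PP\big(K\cap\{|f(\ell^-)|\le r\}\mid\cP\big)\le Cr^c .
\]
\end{Lemma}

\begin{proof}
By the definition of $V$ and compactness of the unit sphere of $V^*$, there is $\rho>0$ such that the $\cP$-measurable event
\[
E=\big\{\PP(|f(\ell^-)|>3\rho\mid\cP)\ge\rho\ \text{ whenever }\|f|_V\|=1\big\}
\]
has probability at least $1/2$. The line $\ell^-$ is $\bigvee_j\cP_j$-measurable. Indeed the symbols determine $\xi^-$ and $\Theta\xi^-$, and orthogonality to $\ell^+$ then determines $\ell^-$. So for some $p$ there is a $\cP_p$-measurable line $\ell'\subset V$ such that $B=\{\angle(\ell',\ell^-)>\rho\}$ has probability less than $\rho/10$. The function
\[
\varphi=\rho\mathbf 1_E-\PP(B\mid\cP)-\mathbf 1_B
\]
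has mean at least $0.3\rho$. Let $K$ be a set on which the Birkhoff averages of $\varphi$ and of $\log\|\hat A^{\pm1}\|$ converge uniformly.

Given $f$, transport it by the cocycle to a form $f^{(j)}$ on $V_j$, rescaled to norm one. The indicator $Y_j$ of the event $|f^{(j)}(\ell'_j)|>2\rho$ is $\cP_{j+p}$-measurable, and
\[
\EE(Y_j\mid\cP_j)\ge\big(\rho\mathbf 1_E-\PP(B\mid\cP)\big)\circ F^j .
\]
Let $r$ be small. On $K\cap\{|f(\ell^-)|\le r\}$ we have $|f^{(j)}(\ell^-_j)|\le Ce^{Cj}r\le\rho$ for $j<J=\lfloor c\log(1/r)\rfloor$. Hence $Y_j\le\mathbf 1_B\circ F^j$ there, and
\[
\sum_{j<J}\big(\EE(Y_j\mid\cP_j)-Y_j\big)\ge\sum_{j<J}\varphi\circ F^j\ge\rho J/4 .
\]
The left side splits into $p$ martingales with bounded increments. By Azuma's inequality, this event has conditional probability at most $Ce^{-cJ}$.
\end{proof}

\subsection{Dimension zero}

\begin{Proposition}\label{prop:zero}
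There are sets $K_1\subset\Omega$ of measure arbitrarily close to one such that $V(K_1)$ is covered by $e^{o(n)}$ balls of radius $e^{-n}$ in the Grassmannian.
\end{Proposition}

\begin{proof}
Let $K$ be a set given by Lemma~\ref{lm:nonconc}, on which Lemma~\ref{lm:indep} holds uniformly. Let $K_1=\{\PP(K\mid\cP)\ge1/2\}$, with a null set removed. We apply Lemma~\ref{lm:indep} with $2n$ in place of $n$. On $K$, the pair $(w,y)$ takes its values in a set $S$ with $|S|\le e^{Nh+o(n)}$. For an atom $p\subset K_1$ of $\cP$, define a function on $S$ by
\[
\psi_p(s)=\PP\big(K\cap\{(w,y)=s\}\mid p\big).
\]
Then $\sum_S\psi_p\ge1/2$ and $\psi_p\le e^{-Nh+o(n)}$.

Suppose that $V(p)$ and $V(p')$ are at distance at least $e^{-n}$. There is a unit linear form which vanishes on $V(p')$ and has norm at least $ce^{-n}$ on $V(p)$. If $\psi_{p'}(w,y)>0$, then the cell $y$ contains a line of $V(p')$, so this form is at most $e^{-2n}$ on $y$. Lemma~\ref{lm:nonconc} now gives
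\[
\sum_S\psi_p\psi_{p'}\le e^{-Nh-cn+o(n)}.
\]
If $J$ atoms have pairwise $e^{-n}$-separated values of $V$, the Cauchy--Schwarz inequality yields
\[
J^2/4\le|S|\sum_S\Big(\sum_p\psi_p\Big)^2\le e^{o(n)}\big(J+J^2e^{-cn}\big).
\]
Hence $J\le e^{o(n)}$.
\end{proof}

\begin{Corollary}\label{cor:isotropic}
Almost surely $V$ is the graph of a linear map $\zeta:W\to\R^2$, defined on a subspace $W\subset\R^d$, such that
\[
\zeta\Theta=\mathrm{Id}\qquad\text{and}\qquad\langle w,w'\rangle=\det(\zeta w,\zeta w')\quad\text{for }w,w'\in W.
\]
In particular $T=\ker\zeta$ is the radical of the intersection form on $W$.
\end{Corollary}

\begin{proof}
Since $V$ is orthogonal to $\ell^+$, the space $V\cap\R^2$ is $0$ or $\xi^+$. In the second case $\xi^+$ is a locally Lipschitz function of $V$. By Proposition~\ref{prop:zero} it then lies in a set of dimension zero, and this has probability zero by \eqref{eq:holder}. So $V$ is the graph of a map $\zeta$, and $\zeta\Theta=\mathrm{Id}$.

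The equivariant subspace $T$ does not contain the top Oseledets line $\Theta\xi^+$. It therefore lies in the sum of the other Oseledets spaces, which is the orthogonal of $\Theta\xi^-$. As $V$ is the sum of $T$ and the graph of $\Theta$, it is almost surely orthogonal to $\ell^-$. But $V$ is $\cP$-measurable and is spanned by the lines $\ell^-$. Hence $V$ is isotropic, which is the stated identity.
\end{proof}

\section{Proof of Theorem~\ref{thm:stat}}\label{sec:dioph}

\begin{Proposition}\label{prop:countable}
Outside a null set, $W$ and $T$ are defined over $\ol\Q$, and $V$ takes only countably many values.
\end{Proposition}

\begin{proof}
Let $z$ and $\bar z$ be two points of law $\PP$ which have the same future $(b_j)_{j\geq0}$ and are otherwise independent. We condition on typical atoms $p,\bar p$ of their $\sigma$-algebras $\cP$. This fixes $V,W,T,\zeta,\xi^+$ and the corresponding barred objects. We will show that $W$ is defined over $\ol\Q$. By symmetry so is $\ol W$, and hence so are the radicals $T$ and $\ol T$. We will then show that
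\[
\bar\zeta^{-1}\zeta:W/T\longrightarrow\ol W/\ol T
\]
is defined over $\ol\Q$. Fixing one typical $\bar p$, this leaves countably many possibilities for $V$.

Fix $\eps>0$ much smaller than $(\lambda-\chi)/d$, and a large number $\Lambda$. Below, $M\to\infty$, and the constants $C$ in exponents depend neither on $M$ nor on $\Lambda$.

\smallskip
\noindent{\bf Step 1: many trajectories with almost the same endpoints.}
Take $K_1$ from Proposition~\ref{prop:zero}, with measure greater than $0.9$. Choose an event $E$ of positive conditional probability on which $z$ lies in a set given by Lemma~\ref{lm:nonconc}. We also require that, for both $z$ and $\bar z$, $\Theta$ is bounded on $E$, and that the Oseledets estimates and the frequencies of visits to $K_1$ converge uniformly on $E$.

For large $M$, each pair in $E$ has a time $m\in[M,2M]$ with $F^mz,F^m\bar z\in K_1$. By the pigeonhole principle there is $E_M\subset E$, of conditional probability $e^{-o(M)}$, on which $m$ is constant and $V_m,\ol V_m$ vary by at most $e^{-\Lambda M}$.

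Choose successively pairs $(z^i,\bar z^i)\in E_M$, for $0\le i\le\max(3,\dim V)$, such that:
\begin{itemize}
\item for $1\le i\le\dim V$, the line $\ell^-(z^i)$ makes an angle at least $e^{-\eps M}$ with the span of the $\ell^-(z^j)$, $1\le j<i$;
\item the lines $\xi^-(z^i)$ are pairwise $e^{-\eps M}$-separated, and so are the lines $\xi^+_m(z^i)$.
\end{itemize}
This is possible because, by Lemma~\ref{lm:nonconc} and \eqref{eq:holder}, each condition excludes a set of conditional probability at most $Ce^{-c\eps M}$.

\smallskip
\noindent{\bf Step 2: integer matrices which almost preserve $V$.}
Let $g_i$, $A_i$, $\bar A_i$ be the products of the first $m$ matrices along $(z^i,\bar z^i)$. For $i\ge1$ put
\[
\gamma_i=g_i^{-1}g_0,\qquad B_i=A_i^{-1}A_0,\qquad\bar B_i=\bar A_i^{-1}\bar A_0 .
\]
Up to an error $e^{-\lambda m+o(M)}$, the matrix $g_i$ has rank one, with kernel $\xi^-(z^i)$, image $\xi_m^+(z^i)$ and norm $e^{\lambda m+o(M)}$. By the separation of these lines, $|\operatorname{tr}\gamma_i|\geq e^{2\lambda m-2\eps M-o(M)}$. So $\gamma_i$ has a real eigenvalue $\rho_i$ with
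\begin{equation}\label{eq:rho}
|\rho_i|\ge e^{2\lambda m-3\eps M}.
\end{equation}

The map $B_i\oplus\gamma_i$ moves $V$ by at most $e^{(C-\Lambda)M}$. We can therefore change $B_i$ by at most $e^{(C-\Lambda)M}$ to get a real matrix $B_i'$ with
\[
B_i'W\subset W\qquad\text{and}\qquad\zeta B_i'=\gamma_i\zeta\ \text{ on }W.
\]
Then $\rho_i$ is an eigenvalue of $B_i'$ on $W$. By \eqref{eq:gap} and \eqref{eq:rho},
\[
\|\textstyle\bigwedge^2B_i'\|\le e^{2(\lambda+\chi)m+o(M)}\le\rho_i^2/2 .
\]
So $\rho_i$ is simple, and all other eigenvalues of $B'_i$ have modulus at most $|\rho_i|/2$. Let $e_i\subset W$ be its eigenline. Since $\rho_i$ occurs on $W/T$, it does not occur on $T$. Hence $\zeta e_i$ is the $\rho_i$-eigenline of $\gamma_i$. The same construction gives lines $\bar e_i\subset\ol W$, and
\begin{equation}\label{eq:match}
\zeta e_i=\bar\zeta\bar e_i .
\end{equation}

The matrix $A_i^{-1}$ sends unit vectors to within $e^{\chi m+o(M)}$ of the line $\Theta\xi^-(z^i)$, and $\|A_0\|\le e^{\lambda m+o(M)}$. With \eqref{eq:rho}, this shows that $e_i$ is within $e^{-(\lambda-\chi)M/2}$ of $\Theta\xi^-(z^i)$. By Step 1, unit vectors of $e_1,\dots,e_{\dim W}$ form a basis of $W$ with determinant at least $e^{-CM}$. Moreover $\zeta e_1,\zeta e_2,\zeta e_3$ are $e^{-CM}$-separated.

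\smallskip
\noindent{\bf Step 3: the approximations stabilize.}
The characteristic polynomial of the integer matrix $B_i$ has modulus at most $e^{(C-\Lambda)M}$ at $\rho_i$. So it has a root $\rho_i^*$ within $e^{(C-\Lambda/d)M}$ of $\rho_i$. The adjugate of $\rho_i-B_i'$ has image $e_i$, and its trace has modulus at least one. Hence one of its columns spans $e_i$ and has norm at least $1/d$. This column is within $e^{(C-\Lambda/d)M}$ of the corresponding column of the adjugate of $\rho_i^*-B_i$. The entries of the latter are algebraic numbers of degree at most $d$ and logarithmic height at most $CM$.

Let $t$ be the ratio of a Pl\"ucker coordinate of $W$ to the largest one. By Step 2, for every large $M$ there is an algebraic number $t_M$ with
\begin{equation}\label{eq:approx}
\deg t_M\le C,\qquad\operatorname{height}(t_M)\le CM,\qquad|t-t_M|\le e^{(C-\Lambda/d)M}.
\end{equation}
If $t_M\ne t_{M+1}$, Liouville's inequality gives $|t_M-t_{M+1}|\ge e^{-CM}$. For large $\Lambda$ this contradicts \eqref{eq:approx}. So $t_M$ is eventually constant, and $t$ is algebraic. Thus $W$ is defined over $\ol\Q$.

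Now fix algebraic bases of $W/T$ and $\ol W/\ol T$. By \eqref{eq:match}, $\bar\zeta^{-1}\zeta$ takes the three $e^{-CM}$-separated lines $e_1,e_2,e_3$ to $\bar e_1,\bar e_2,\bar e_3$. This determines it up to a scalar. So the ratios of its entries also satisfy \eqref{eq:approx}, and they are algebraic. The scalar is algebraic too, because the map respects the intersection forms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stat}]
If $\nu$ is $G$-invariant, we are in case (1) by~\S\ref{sec:EM}(a). Suppose it is not. The surfaces of a given type whose graph lies in a given $V$ have their periods in one translate of $T\otimes\R^2$. So by Corollary~\ref{cor:isotropic} and Proposition~\ref{prop:countable}, $\nu$ is carried by countably many algebraic isotropic leaves.

Consider the algebraic isotropic leaves of the least dimension for which one of them has positive measure. Two of them meet in a countable union of pieces of smaller algebraic isotropic leaves, hence in a null set. So only finitely many have maximal measure. Since $\nu(L)=\sum_g\mu(g)\nu(g^{-1}L)$, these are permuted by $\Gamma$. By ergodicity they carry $\nu$.

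Let $L$ be one of them. Its stabilizer has finite index in $\Gamma$. Let $\gamma L=L$ and $(x,T)\in L$. Compose the identification $H_x\to H_{\gamma x}$ with parallel transport along a path in $L$ from $(\gamma x,T)$ to $(x,T)$. This gives an integral automorphism $\phi$ of $H_x$ which preserves the intersection form, $T$ and $W$. Since $\Theta$ is constant modulo $T$ along $L$, we have $\phi\Theta_x\equiv\Theta_x\gamma$ modulo $T$. So $\phi$ acts on $W/T$ as $\gamma$ does on $\R^2$.

The space $W/T$ is a subquotient of absolute cohomology. Hence the eigenvalues of $\gamma$ are roots of a monic reciprocal integer polynomial of degree $2\mathsf g$, and $\operatorname{tr}\gamma$ is an algebraic integer of degree at most $\mathsf g$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

The semigroup $\Gamma$ has a finite subset which generates a Zariski dense subgroup and contains the element given by $(*)$. So it suffices to prove the equidistribution statement.

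Let $\M=\ol{Gx}$, let $\nu_k=\frac1k\sum_{j<k}\mu^{*j}*\delta_x$, and let $\nu$ be the limit of a subsequence. By Proposition~\ref{prop:rec}, $\nu$ is a stationary probability measure. Condition $(*)$ excludes case (2) of Theorem~\ref{thm:stat}. Hence $\nu=\sum c_\NN m_\NN$, where the sum is over affine invariant submanifolds $\NN\subset\M$.

Suppose that $c_\NN>0$ for some $\NN\ne\M$, and take such an $\NN$ of least dimension. Then $x\notin\NN$ and $\nu|_\NN=c_\NN m_\NN$. We show that $\NN$ repels the walk. As in~\cite{BS}, a drift in logarithmic distance will be enough.

At a smooth point $y$ of $\NN$, the normal space is $(H_y/H_\NN)\otimes\R^2$. Give it the quotient of the Finsler norm, and put
\[
\Delta_n(y)=\sup_{w\ne0}\int\log\frac{\|w\|_y}{\|gw\|_{gy}}\,d\mu^{*n}(g)\le Cn .
\]

\begin{Lemma}
For large $n$ we have $\int\Delta_n\,dm_\NN<0$.
\end{Lemma}

\begin{proof}
By Proposition~\ref{prop:rec}, passing to Euclidean norms changes $\Delta_n(y)$ by a quantity bounded in $n$. Given $w$, choose a unit linear form $f$ on $H_y/H_\NN$ such that $v=(f\otimes1)w\in\R^2$ satisfies $|v|\ge c|w|$. Let $A'(g,y)$ be the cocycle on the quotient of $H_y$ by the tautological plane. Since $H_\NN$ contains this plane,
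\[
|gv|\le\|A'(g,y)^{-1}\|\,|gw| .
\]
The mean of $\frac1n\log(|gv|/|v|)$ tends to $\lambda$, uniformly in $v$. Apply \eqref{eq:gap} to the ergodic components of $m_\NN$, and use \eqref{eq:cocycle} for domination. For almost every $y$, the mean of $\frac1n\log\|A'(g,y)^{-1}\|$ then has a limit smaller than $\lambda$. Hence $\limsup\Delta_n(y)/n<0$ almost everywhere, and Fatou's lemma applies.
\end{proof}

Fix such an $n$. For $R>0$ and $y\notin\NN$ put
\[
\rho_R(y)=\max\big(0,-\log\dist(y,\NN)-R\big),\qquad\varphi_R(y)=\int\rho_R(gy)\,d\mu^{*n}(g)-\rho_R(y).
\]
Extend $\varphi_R$ to $\NN$ by upper limits. It is upper semicontinuous and bounded by $Cn$, and it vanishes where $\dist(y,\NN)>e^{Cn-R}$. Near a smooth point of $\NN$, the distance to $\NN$ is given to first order by the norm on the normal space. Thus $\varphi_R\le\Delta_n$ at smooth points.

Since $\rho_R\ge0$, a telescoping sum gives $\int\varphi_R\,d\nu_k\ge-O(1/k)$. By semicontinuity $\int\varphi_R\,d\nu\ge0$. Letting $R\to\infty$, we get $c_\NN\int\Delta_n\,dm_\NN\ge0$, a contradiction. Hence $\nu=m_\M$, and Theorem~\ref{thm:main} is proved.\qed

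\section{Proof of Theorem~\ref{thm:lattice}}\label{sec:lattice}

Let $\M=\ol{Gx}$ and $Y=G/\Gamma$, with Haar measure $m_Y$. Apply the averages of \S\ref{sec:EM}(b) to the point $(x,\Gamma)\in\M\times Y$. Expanding horocycles equidistribute in $Y$, so any limit is a $P$-invariant probability measure with marginals $m_\M$ and $m_Y$. If it is the product measure, then $G(x,\Gamma)$ is dense in $\M\times Y$, and so $\Gamma x$ is dense in $\M$. By ergodic decomposition, it suffices to prove the following.

\begin{Proposition}
Let $\rho$ be an ergodic $P$-invariant probability measure on $\M\times Y$ with marginals $m_\M$ and $m_Y$. If $\rho\ne m_\M\otimes m_Y$, then $\M$ has rank one.
\end{Proposition}

\begin{proof}
Let $\rho_q$ be the conditional measure on $Y$ above $q\in\M$. Let $\sigma$ be the leafwise measures for the action of $U$ on the second factor. They are invariant under the diagonal action of $U$. If they are Lebesgue measure, then the $\rho_q$ are $U$-invariant. Their average $m_Y$ is $U$-ergodic, so $\rho$ is the product. By Lemma~\ref{lm:leafwise} and ergodicity, $\sigma$ is therefore almost everywhere aperiodic.

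For $Z=\left(\begin{smallmatrix}\alpha&\beta\\ \gamma&-\alpha\end{smallmatrix}\right)$ put $[Z]=|\alpha|+|\gamma|^{1/2}$. We have
\[
\Ad(u_s)Z=\begin{pmatrix}\alpha+\gamma s&\beta-2\alpha s-\gamma s^2\\ \gamma&-\alpha-\gamma s\end{pmatrix}.
\]

\smallskip
\noindent{\bf Step 1: a H\"older estimate.}
Let $K$ be a compact set, of measure close to one, on which $\sigma$ is continuous, aperiodic and compatible with translations. By the maximal ergodic theorem there is a compact set $K'\subset K$, of measure close to one, whose points have the following property. In every interval $[0,S]$, at least $90\%$ of the times $s$ satisfy $u_sz\in K$ and $\sigma(u_sz)=\sigma(z)$. We claim that for sufficiently close points $(q,y)$ and $(q',e^Zy)$ of $K'$,
\begin{equation}\label{eq:hold}
[Z]\le\dist(q,q')^{1/3}.
\end{equation}

Otherwise there is a sequence of such pairs with $Z\to0$ and $\dist(q,q')<[Z]^3$. We may assume that $(\alpha/[Z],\gamma/[Z]^2)$ tends to some $(\bar\alpha,\bar\gamma)\ne0$. Choose $t_0>0$ with $2\bar\alpha t+\bar\gamma t^2\ne0$ on $(0,t_0]$. There is a time $s$, with $s[Z]\in[t_0/2,t_0]$, which is good for both points. Then $\dist(u_sq,u_sq')\to0$, and a subsequence of $\Ad(u_s)Z$ tends to a nonzero element of $\operatorname{Lie}U$. In the limit we get two points of $K$ with the same $\sigma$, which differ by a nontrivial element of $1\times U$. This contradicts aperiodicity.

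\smallskip
\noindent{\bf Step 2: the fibres are finite.}
Take $q=q'$ in \eqref{eq:hold}. For almost every $(q,y)\in K'$ we find $\rho_q(u_{[-1,1]}y)>0$. Applying $a_{-t}$ shrinks this arc and preserves its mass. By Poincar\'e recurrence, $\rho_q(\{y\})>0$. By ergodicity $\rho_q$ is uniform on a finite set $\Phi(q)$ of constant size, and $\Phi(a_tq)=a_t\Phi(q)$. Taking $K'$ large, we find a compact set $\mathcal C\subset\M$ of measure greater than $0.9$, on which $\Phi$ is continuous and has its graph in $K'$.

\smallskip
\noindent{\bf Step 3: stable and unstable leaves are preserved.}
Choose $\mathcal C'\subset\mathcal C$ of positive measure on which the frequencies of visits to $\mathcal C$ under $a_{\pm t}$ converge uniformly. By Forni's theorem we may also assume that the local stable and unstable leaves of points of $\mathcal C'$ contract at a uniform exponential rate. We shrink $\mathcal C'$ to a set of very small diameter in a period chart of $\M$, and choose a continuous map $\psi:\mathcal C'\to G$ with $\psi(q)\Gamma\in\Phi(q)$.

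Let $q,q'\in\mathcal C'$ satisfy $\operatorname{Re}q=e^r\operatorname{Re}q'$, so that $a_rq'$ is on the stable leaf of $q$. Write $a_r\psi(q')=e^Z\psi(q)$, with $Z$ small. For any fixed $\eps>0$ there are times $t_j\uparrow\infty$, with $0\le t_0\le C$ and $t_{j+1}-t_j\le\eps t_j+C$, such that $a_{t_j}q$ and $a_{t_j+r}q'$ both lie in $\mathcal C$. At time $t_j$ there is a unique small $Z_j$ with
\[
e^{Z_j}a_{t_j}\psi(q)\Gamma\in\Phi(a_{t_j+r}q').
\]
By \eqref{eq:hold}, $[Z_j]\le\eps'e^{-ct_j}$, where $\eps'$ tends to $0$ with the diameter of $\mathcal C'$. If $\eps<c$, then $\Ad(a_{t_j-t_{j+1}})Z_{j+1}$ is small, so it equals $Z_j$. In the same way $Z_0=\Ad(a_{t_0})Z$. Thus $\Ad(a_{t_j})Z=Z_j$ stays bounded, and its diagonal tends to zero. Hence $Z$ is strictly lower triangular, and the first row of $\psi(q)$ is $e^r$ times that of $\psi(q')$.

If instead $\operatorname{Im}q=e^{-r}\operatorname{Im}q'$, the same argument in negative time gives $[\Ad(a_{-t_j})Z]\to0$. Then $Z$ is strictly upper triangular, and the second row of $\psi(q)$ is $e^{-r}$ times that of $\psi(q')$.

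\smallskip
\noindent{\bf Step 4: the intersection form has rank two.}
By Step 3, the rows of $\psi(q)$ are $\psi_1(\operatorname{Re}q)$ and $\psi_2(\operatorname{Im}q)$, where $\psi_1,\psi_2$ are positively homogeneous of degree one. Since $\det\psi(q)=1=\langle\operatorname{Re}q,\operatorname{Im}q\rangle$, we obtain
\[
\langle w,w'\rangle=\det\big(\psi_1(w),\psi_2(w')\big)
\]
for all $(w,w')$ in a set $E\subset H_\M\times H_\M$ of positive Lebesgue measure.

By H\"older's inequality, the tuples $(w_1,w_2,w_3,w_1',w_2',w_3')$ with all nine pairs $(w_i,w'_j)$ in $E$ form a set of positive measure. On this set the $3\times3$ matrix $(\langle w_i,w_j'\rangle)$ has rank at most two. Its determinant is a polynomial, so it vanishes identically. The intersection form on $H_\M$ therefore has rank two, and $\M$ has rank one.
\end{proof}

\end{document}
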